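\documentclass[12pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsfonts,amssymb,amsmath,amsthm,hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Nil}{\mathcal{N}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\Norm}{\operatorname{Norm}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\SL}{\operatorname{SL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

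\title[Convolution smoothing and the Sobolev gap]{Convolution smoothing and the Sobolev gap of Harish-Chandra modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $G$ be a real reductive group and let $w$ be a weight on $G$. The Sobolev gap of a Harish-Chandra module $V$ is the number of derivatives needed to compare any two $G$-continuous norms on $V$ of growth at most $w$. We prove that it is bounded by a constant depending only on $G$ and $w$. This settles the uniform finiteness problem left open by Bernstein, Ganguly, Kr\"otz, Kuit and Sayag, and the argument gives a short proof of the Casselman--Wallach theorem. Furthermore, for $w=1$, we compute the gap of every irreducible tempered representation from its wave front set and determine the largest gap in the unitary dual of $G$.
\end{abstract}

\maketitle

\section{Introduction}
A Harish-Chandra module $V$ of a real reductive group $G$ can be completed to a Banach representation of $G$ in many ways. For instance, a principal series carries all the Lebesgue and Sobolev norms of the flag manifold. The theorem of Casselman and Wallach \cite{Casselman,Wallach} states that all these completions have the same smooth vectors, and is therefore a basic link between algebraic representation theory and analysis. In the formulation of Bernstein and Kr\"otz \cite{B-K}, it says that any two $G$-continuous norms on $V$ dominate each other after a finite loss of derivatives. The proofs in these works rest on the structure theory of Harish-Chandra modules, and the loss is allowed to depend on $V$.

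Bernstein, Ganguly, Kr\"otz, Kuit and Sayag \cite{BGKKS} measured this loss by the \emph{Sobolev gap} $s(V,w)$, where the weight $w$ bounds the growth of the norms under consideration; see Definition \ref{def-gap}. They computed it on the unitary dual of $\SL(2,\R)$, obtained uniform bounds for the discrete series and the minimal principal series of general groups, and gave applications to automorphic functionals. Whether the gap is uniformly bounded on all Harish-Chandra modules was left open.

The first part of this article gives a positive answer. We show that
$$
\sup_V s(V,w)<\infty
$$
for every $G$ and $w$, with no restriction on the length or the infinitesimal character of $V$ (Corollary \ref{uniform}). The constants in the estimates are controlled as well. For modules with infinitesimal character $\lambda$, they depend on the two norms only through $w$ and the $K$-types of size $O(1+|\lambda|)$ (Theorem \ref{main}). We use neither the Casselman--Wallach theorem nor any classification or embedding of Harish-Chandra modules, so that we also obtain an independent proof of that theorem.

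Our starting point is the idea by which Debrouwere \cite{Deb} proved quasinormability and $(\Omega)$ for the smooth vectors of a $C_0$-group (see \cite{D-H-V} for Lie groups). One replaces a vector by its convolution with a kernel of width $r$, estimates the error in terms of $r$, and adjusts $r$ to the problem at hand. We do this for vectors whose $K$-types have size at most $1/r$. The center of the enveloping algebra then allows us to use any kernel whose Fourier transform equals $1$ near a fixed compact part of the nilpotent cone. Finitely many elements of $G$ suffice to move each point of this part close to the origin. Consequently, a comparison of two norms on the $K$-types of size at most $R/2$ extends to those of size at most $R$, at the cost of a factor that is independent of $V$. The convolution operators involved are those of Howe \cite{Howe} and Nelson and Venkatesh \cite{N-V}. Contraction of nilpotent elements plays a comparable role in the theory of minimal $K$-types of $p$-adic groups \cite{M-P}.

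The second part concerns the value of the gap for $w=1$. Given a nilpotent element $e$ with $\mathfrak{sl}_2$-triple $(h,e,f)$, let $\gamma(e)$ be half the sum of the positive eigenvalues of $\ad h$. We prove that
$$
s(V,1)\leq \max_{e\in \WF(V)}\gamma(e)
$$
for every unitary $V$, with equality if $V$ is irreducible and tempered (Theorem \ref{sharp}). Here $\WF(V)$ is the wave front set. This determines the largest gap in the unitary dual of $G$; for $\SL(n,\R)$ it is $n(n^2-1)/6$. To our knowledge, exact values were so far available only for $\SL(2,\R)$. We do not know whether equality holds for all non-tempered unitary modules.

Section \ref{sect-prelim} collects the definitions and the standard facts that we need. The approximation by convolution is established in Section \ref{sect-conv}, and uniform finiteness is deduced from it in Section \ref{sect-uniform}. Unitary representations are treated in Section \ref{sect-unitary}.

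\section{Preliminaries}\label{sect-prelim}
We set up the notation for reductive groups, recall the definition of the Sobolev gap and restate it in terms of $K$-types. Our general references are \cite{Wallach,B-K} and, for nilpotent orbits, \cite{C-M}. As usual, $\D$ and $\mathcal S$ denote test functions and Schwartz functions.

Let $G$ be a real reductive group in the Harish-Chandra class, with maximal compact subgroup $K$ and Cartan involution $\theta$. Fix an $\Ad(G)$- and $\theta$-invariant symmetric bilinear form $B$ on $\g$ such that $|x|^2=-B(x,\theta x)$ is positive definite. We write $\xi_\kk$ for the orthogonal projection of $\xi\in\g$ onto $\kk$. Fix an Iwasawa decomposition $G=KAN$, with half sum of positive roots $\rho$. For $g\in K\exp(H)K$ with $H\in\mathfrak a$ dominant, set $J(g)=e^{2\rho(H)}$. This is the product of the singular values of $\Ad(g)$ that exceed $1$. Hence $J(g)=J(g^{-1})$ is the operator norm of $g$ on the exterior algebra $\bigwedge\g$.

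Let $\Nil$ be the cone of nilpotent elements of $[\g,\g]$. It consists of finitely many $G$-orbits and is the common zero set of homogeneous invariant polynomials $I_0,\ldots,I_l$ of degrees $d_j\geq1$. We take
$$
I_0(\xi)=B(\xi,\xi)=|\xi|^2-2|\xi_\kk|^2 .
$$
The \emph{symbol} of an element of order $d$ of the enveloping algebra $U(\g)$ is the homogeneous polynomial obtained by substituting $iB(Y,\xi)$ for each $Y\in\g$ in its terms of order $d$. Symmetrization provides central elements $z_j\in U(\g)$ of order $d_j$ with symbol $I_j$.

A Harish-Chandra module is a finitely generated admissible $(\g,K)$-module $V$. Given an integer $m\geq1$ and $\Lambda\geq1$, we say that $V$ has \emph{type} $(m,\Lambda)$ if, for each $j$, there is a monic polynomial $P_j$ of degree $m$, with roots of modulus at most $\Lambda^{d_j}$, such that $P_j(z_j)V=0$. Every Harish-Chandra module has some type. A module with infinitesimal character $\lambda$ has type $(1,C(1+|\lambda|))$, where $C$ depends only on $G$.

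A \emph{globalization} of $V$ is a strongly continuous Banach representation $(\pi,E)$ of $G$ whose module of $K$-finite vectors is $V$. The restriction of its norm to $V$ is called a \emph{$G$-continuous norm}. A \emph{weight} is a locally bounded submultiplicative function $w:G\to(0,\infty)$. We call $E$ \emph{$w$-bounded} if $\|\pi(g)\|\leq w(g)$ for all $g$. We denote by $\Norm(V,w)$ the set of $G$-continuous norms for which $\|\pi(g)\|\leq Cw(g)$ with some $C$. Such a norm is equivalent to $v\mapsto\sup_g\|\pi(g)v\|/w(g)$, which makes $E$ $w$-bounded.

For a $K$-type $\tau$ set $|\tau|=|\lambda_\tau+\rho_K|$. Here $\lambda_\tau$ is the highest weight of an irreducible constituent $\sigma$ of $\tau$ under the identity component $K_0$, and $\rho_K$ is the half sum of the positive roots of $\kk$. If $(X_i)$ is an orthonormal basis of $\kk$, then $\Delta_K=|\rho_K|^2-\sum X_i^2$ acts on $\tau$ by $|\tau|^2$ and has symbol $|\xi_\kk|^2$. Let $V_R$ be the sum of the isotypic components of $V$ with $|\tau|\leq R$; it is finite-dimensional. For a function $F$, we write $F(|\tau|)$ for the operator that multiplies each isotypic component by the corresponding value of $F$.

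\begin{definition}[\cite{BGKKS}]\label{def-gap}
For a $G$-continuous norm $q$ set $q_s(v)=q((1+|\tau|^2)^{s/2}v)$. If $\Norm(V,w)\neq\emptyset$, the Sobolev gap of $V$ is
$$
s(V,w)=\inf\{s\geq0 \mid \forall p,q\in\Norm(V,w)\ \exists C>0:\ p\leq Cq_s\}.
$$
\end{definition}

Functions of $|\tau|$ are convolution operators (cf.\ \cite{D-W}). Indeed, Kirillov's character formula \cite{Kirillov} reads
$$
\mathsf j(x)\operatorname{tr}\sigma(\exp x)=\dim\sigma\int_{K_0}e^{(\lambda_\tau+\rho_K)(\Ad(k)x)}\dd k,\qquad x\in\kk,
$$
where $\lambda_\tau+\rho_K\in i\kk^*$ and $\mathsf j$ is a continuous invariant function with $|\mathsf j|\leq1=\mathsf j(0)$. For even $F\in\D(\R)$, let $F^\flat\in\mathcal S(\kk)$ be the radial function with Fourier transform $F(|\cdot|)$. By Schur's lemma,
\begin{equation}\label{multiplier}
F(r|\tau|)=\int_\kk F^\flat(x)\,\mathsf j(rx)\,\pi(\exp rx)\dd x,\qquad r>0 .
\end{equation}
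On a $w$-bounded globalization this operator has norm at most $\|F^\flat\|_{L^1}\sup_Kw$.

Fix an even $\eta\in\D(\R)$ with $0\leq\eta\leq1$, $\eta=1$ on $[-1,1]$ and $\supp\eta\subseteq[-2,2]$, and put
$$
S_R=\eta(|\tau|/R),\qquad R>0 .
$$
The operators $S_R$ are uniformly bounded, map $E$ into $V_{2R}$ and fix $V_R$ pointwise.

\begin{lemma}\label{gap-types}
The gap $s(V,w)$ is the infimum of all $s\geq0$ such that for all $p,q\in\Norm(V,w)$ there is $C>0$ with
\begin{equation}\label{poly}
p(v)\leq CR^sq(v),\qquad v\in V_R,\ R\geq1 .
\end{equation}
\end{lemma}
\begin{proof}
Set $Q_0=S_1$ and $Q_j=S_{2^j}-S_{2^{j-1}}$ for $j\geq1$. For $t\in\R$ the functions $(4^{-j}+x^2)^{t/2}(\eta(x)-\eta(2x))$ form a bounded subset of $\D(\R)$. By \eqref{multiplier}, $Q_j(1+|\tau|^2)^{t/2}$ therefore has $q$-operator norm $O(2^{jt})$. If \eqref{poly} holds and $t>s$, then
$$
p(v)\leq C\sum_j2^{js}q(Q_jv)\leq C'\sum_j2^{j(s-t)}q_t(v)\leq C''q_t(v).
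$$
Conversely, $q_s(v)\leq C\sum_{2^{j}\leq 2R}2^{js}q(v)\leq C'R^tq(v)$ for $v\in V_R$ and $t>s\geq0$.
\end{proof}

Finally, let $(\pi,E)$ and $(\pi',E')$ be globalizations of $V$ and $V'$, and let $T:V\to V'$ be a $(\g,K)$-morphism. Then
\begin{equation}\label{intertwine}
S_R\,\pi'(g)Tv=TS_R\,\pi(g)v,\qquad v\in V,\ g\in G,\ R>0 .
\end{equation}
Indeed, both sides take values in $V'_{2R}$, and they are real analytic in $g$ because $K$-finite matrix coefficients are. Their derivatives of all orders agree on $K$, which meets every component of $G$.

\section{Convolution with respect to a globalization}\label{sect-conv}
Throughout this section $(\pi,E)$ is a $w$-bounded globalization of a Harish-Chandra module $V$. For small $r$, the map $x\mapsto\pi(\exp rx)$ is close to a $C_0$-group on the vector space $\g$. We first record what this implies for convolution operators. These rules are familiar for unitary representations \cite{Howe,N-V}; we prove them because we need them uniformly on Banach spaces. We then establish the approximation result on which the rest of the paper depends.

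Let $U\subset\g$ be an open ball about $0$ on which $\exp$ is a diffeomorphism onto its image. Fix an even $\kappa\in\D(U)$ with $0\leq\kappa\leq1$ and $\kappa=1$ near $0$. If $\mu$ is a finite complex measure on $\g$ and $a(\xi)=\widehat\mu(\xi)=\int e^{iB(x,\xi)}\dd\mu(x)$, we define
$$
\Op_r(a)v=\int_\g\kappa(rx)\,\pi(\exp rx)v\dd\mu(x),\qquad v\in E,\ r>0 .
$$
This applies to $a\in\D(\g)$, to constants and to $a(\xi)=F(|\xi_\kk|)$ with $F\in\D(\R)$ even. Clearly,
\begin{equation}\label{bounded}
\|\Op_r(a)\|\leq\|\mu\|\sup_{\exp(\supp\kappa)}w .
\end{equation}
Moreover, $\Op_r(a(t\,\cdot))=\Op_{tr}(a)$ for $t>0$, and $\Op_r(a)v\to a(0)v$ as $r\to0^+$. If $\pi$ is unitary, then $\Op_r(a)^*=\Op_r(\overline a)$.

In the next two lemmas, $o(1)$ and $O(r)$ refer to the operator norm as $r\to0^+$. They are uniform over all $V$ and all $w$-bounded $E$.

\begin{lemma}\label{calculus}
Let $a\in\D(\g)$, let $b$ be the Fourier transform of a finite measure, let $g\in G$ and let $F\in\D(\R)$ be even. Then,
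\begin{itemize}
\item[$(i)$] $\Op_r(a)\Op_r(b)=\Op_r(ab)+o(1)$.
\item[$(ii)$] $\pi(g)^{-1}\Op_r(b)\pi(g)=\Op_r(b\circ\Ad(g))+o(1)$.
\item[$(iii)$] $F(r|\tau|)=\Op_r(F(|\xi_\kk|))+o(1)$.
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{bounded} and approximation in total variation, it is enough to prove $(i)$ and $(ii)$ for $a=\widehat f$ and $b=\widehat\mu$, where $f\in C_c(\g)$ and $\mu$ has compact support. For small $r$ the cutoff $\kappa$ then plays no role, and $(ii)$ holds without error term.

As $r\to0^+$, the injective maps $x\mapsto r^{-1}\log(\exp rx\exp ry)$ converge to $x\mapsto x+y$ in $C^1$ on compact sets, uniformly for $y\in\supp\mu$. The images of $f\dd x$ under these maps thus converge to $f(\cdot-y)\dd x$ in total variation, uniformly in $y$. Integration against $\mu$ gives $(i)$.

Statement $(iii)$ follows from \eqref{multiplier}, since $\int_\kk|F^\flat(x)|\,|\mathsf j(rx)-\kappa(rx)|\dd x\to0$.
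\end{proof}

\begin{lemma}\label{derivatives}
Let $a\in\D(\g)$.
\begin{itemize}
\item[$(i)$] If $D\in U(\g)$ has order $d$ and symbol $I$, then $r^d\Op_r(a)\,{\rm d}\pi(D)=\Op_r(aI)+O(r)$ on the space $E^\infty$ of smooth vectors.
\item[$(ii)$] Let $\mathcal Y\subset\g$ be compact, with $B(Y,\xi)\neq0$ for all $Y\in\mathcal Y$ and $\xi\in\supp a$. For every $n\in\N$ there is $C>0$ such that
$$
\|\Op_r(a)v\|\leq Cr^n\sum_{j=0}^n\|{\rm d}\pi(Y)^jv\|,\qquad v\in E^\infty,\ Y\in\mathcal Y,\ r\leq1 .
$$
\end{itemize}
\end{lemma}
\begin{proof}
For $b\in\D(U)$ and $f\in\mathcal S(\g)$ write
$$
[b,f]_r=\int_\g b(x)\,r^{-\dim\g}f(x/r)\,\pi(\exp x)\dd x,
$$
so that $\Op_r(\widehat f)=[\kappa,f]_r$. Let $\mathcal A$ be the set of finite sums of families $(r^j[b,f]_r)_{0<r\leq1}$ with $j\geq0$ and $\supp\widehat f\subseteq\supp a$. Each such family is uniformly bounded on $E$.

In exponential coordinates, the left-invariant vector field of $Y\in\g$ has the form $\partial_Y+\sum_{i,j}x_ic_{ij}(x)\partial_j$, where the $c_{ij}$ are smooth on $U$ and linear in $Y$. Integration by parts gives
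\begin{align*}
r[b,f]_r\,{\rm d}\pi(Y)={}&-[b,\partial_Yf]_r-r[\partial_Yb,f]_r\\
&-r\sum_{i,j}\big([bc_{ij},\partial_j(x_if)]_r+r[\partial_j(bc_{ij}),x_if]_r\big).
\end{align*}
Differentiation and multiplication by polynomials do not enlarge the support of $\widehat f$. Hence, if $\supp\widehat f\subseteq\supp a$,
\begin{equation}\label{parts}
r[b,f]_r\,{\rm d}\pi(Y)\in[b,-\partial_Yf]_r+r\mathcal A .
\end{equation}
The Fourier transform of $-\partial_Yf$ is $iB(Y,\cdot)\widehat f$, so $(i)$ follows by induction on $d$.

In the situation of $(ii)$ we may divide $\widehat f$ by $iB(Y,\cdot)$. Then \eqref{parts} shows that $\mathcal A\subseteq r\mathcal A\,{\rm d}\pi(Y)+r\mathcal A$. We apply this $n$ times to $\Op_r(a)$. The finitely many functions $b$ and $f$ that arise depend continuously on $Y\in\mathcal Y$, which proves $(ii)$.
\end{proof}

For unitary modules, the following subset of $\Nil$ will lead to better estimates. It is Howe's wave front set \cite{Howe}, expressed through the parameter $r$. Only the description given here will be used.

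\begin{definition}
Let $V$ be unitary and let $E$ be its Hilbert completion. A point $e\in\Nil$ lies outside $\WF(V)$ if it has an open neighbourhood $O$ in $\g$ such that $\|\Op_r(a)\|=O(r^n)$ for all $a\in\D(O)$ and $n\in\N$. The remaining points of $\Nil$ form the closed set $\WF(V)$.
\end{definition}

We come to the approximation result. The first step of its proof is the counterpart of \cite[Prop.\ 3.3]{Deb}.

\begin{proposition}\label{approx}
Let $W=\Nil$, or let $E$ be unitary and $W=\WF(V)$. Let $\chi\in\D(\g)$ be equal to $1$ near $Z=\{\xi\in W\mid|\xi|\leq3\}$. Then,
$$
\lim_{R\to\infty}\ \sup\{\|v-\Op_{1/R}(\chi)v\| \mid v\in V_R,\ \|v\|\leq1\}=0 .
$$
If $W=\Nil$ and $m$ is fixed, the convergence is uniform over all $w$-bounded globalizations of modules of type $(m,\Lambda)$, as $R/\Lambda\to\infty$.
\end{proposition}
\begin{proof}
Let $V$ have type $(m,\Lambda)$, let $R\geq\Lambda$ and set $r=1/R$. Let $v\in V_R$ with $\|v\|\leq1$. For $a\in\D(\g)$ and $0<t\leq r$, apply $t^{md_j}\Op_t(a)$ to the equation $P_j(z_j)v=0$. The coefficient of $z_j^{m-i}$ in $P_j(z_j)$ has modulus at most $2^m\Lambda^{id_j}$, and $t\Lambda\leq1$. Lemma \ref{derivatives}$(i)$ therefore yields
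\begin{equation}\label{central}
\|\Op_t(aI_j^m)v\|\leq Ct\Lambda .
\end{equation}
By \eqref{multiplier} with $F(x)=x^2\eta(x)$, we have $\|\Delta_Kv\|\leq CR^2$. The same lemma then gives
\begin{equation}\label{compact}
\|\Op_t(a|\xi_\kk|^2)v\|\leq C\big((tR)^2+t\big).
\end{equation}
The constants depend only on $G$, $w$, $m$ and $a$.

Set $\varphi(\xi)=\eta(|\xi|)$ and $\psi=\varphi(\cdot/2)-\varphi\in\D(\g\setminus\{0\})$. The origin is the only common zero of $I_0^m$ and $|\xi_\kk|^2$, so $\psi=a_1I_0^m+a_2|\xi_\kk|^2$ for some $a_1,a_2\in\D(\g)$. By \eqref{central} and \eqref{compact},
$$
\|\Op_{t/2}(\varphi)v-\Op_t(\varphi)v\|=\|\Op_t(\psi)v\|\leq CtR .
$$
Summing over $t,t/2,t/4,\ldots$, we obtain
\begin{equation}\label{jackson}
\|v-\Op_t(\varphi)v\|\leq CtR,\qquad 0<t\leq r .
\end{equation}

Next, we claim that $\Op_r(a)v\to0$, with the asserted uniformity, for every $a\in\D(\g\setminus Z)$. A point of $\Nil$ with $|\xi|>3$ satisfies $|\xi_\kk|=|\xi|/\sqrt2>2$. By a partition of unity, it thus suffices to treat three cases. If some $I_j$ has no zero on $\supp a$, the claim follows from \eqref{central} applied to $a/I_j^m$. If $|\xi_\kk|>2$ on $\supp a$, then Lemma \ref{calculus} gives
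$$
\Op_r(a)v=\Op_r(a)S_Rv=\Op_r\big(a\,\eta(|\xi_\kk|)\big)v+o(1)=o(1).
$$
The last case occurs only for $W=\WF(V)$. There $a$ is supported in a small neighbourhood of a point of $\Nil\setminus\WF(V)$, and the claim holds by definition.

Finally, fix $0<\delta\leq1$. By \eqref{jackson} with $t=\delta r$ and Lemma \ref{calculus}$(i)$,
$$
\|v-\Op_r(\chi)v\|\leq C\delta+\big\|\Op_r\big((1-\chi)\varphi(\delta\,\cdot)\big)v\big\|+o(1),
$$
where $C$ does not depend on $\delta$. The middle term tends to $0$ by the claim. Since $\delta$ is arbitrary, the proof is complete.
\end{proof}

\section{Uniform finiteness of the Sobolev gap}\label{sect-uniform}
The aim of this section is to solve the following problem. We do so by proving a quantitative continuity theorem for morphisms of Harish-Chandra modules.

\begin{problem}[cf.\ \cite{BGKKS}]\label{problem}
\emph{Given a weight $w$, is $s(V,w)$ bounded as $V$ runs over the Harish-Chandra modules with $\Norm(V,w)\neq\emptyset$?}
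\end{problem}

\begin{theorem}\label{main}
There are $s_0\geq0$ and a compact set $Q\subset G$, depending only on $G$, with the following property. Let $w$ be a weight, let $m\geq1$ and set
$$
s=s_0+4\log_2\sup_Qw .
$$
Then there is $C_0=C_0(G,w,m)\geq1$ such that, for all $w$-bounded globalizations $E$ and $E'$ of Harish-Chandra modules $V$ and $V'$, with $V'$ of type $(m,\Lambda)$, and all $(\g,K)$-morphisms $T:V\to V'$,
$$
\|T|_{V_R}\|_{E\to E'}\leq\Big(\frac{2R}{C_0\Lambda}\Big)^{s}\,\|T|_{V_{C_0\Lambda}}\|_{E\to E'},\qquad R\geq C_0\Lambda .
$$
\end{theorem}

The norm on the right is finite because $V_{C_0\Lambda}$ is finite-dimensional. Taking for $T$ the identity and using Lemma \ref{gap-types}, we obtain the answer to Problem \ref{problem}.

\begin{corollary}\label{uniform}
Let $w$ be a weight. Every Harish-Chandra module $V$ with $\Norm(V,w)\neq\emptyset$ satisfies $s(V,w)\leq s_0+4\log_2\sup_Qw$.
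\end{corollary}

Any two $G$-continuous norms belong to $\Norm(V,w)$ for a suitable $w$. Hence Corollary \ref{uniform} contains the Casselman--Wallach theorem in the form given in \cite{B-K}.

The proof of Theorem \ref{main} requires a covering lemma, which we state in the precise form needed in the next section. For $e\in\Nil\setminus\{0\}$, choose an $\mathfrak{sl}_2$-triple $(h,e,f)$ with $[h,e]=2e$, let $\g_j$ be the $j$-eigenspace of $\ad h$ and set
$$
\gamma(e)=\frac12\sum_{j>0}j\dim\g_j .
$$
This number depends only on the orbit of $e$. We put $\gamma(0)=0$ and $\gamma(W)=\max_{e\in W}\gamma(e)$ for non-empty $W\subseteq\Nil$.

\begin{lemma}\label{cover}
Let $W\subseteq\Nil$ be non-empty. There is $C>0$ such that for every $L\geq1$ there are $g_1,\ldots,g_\nu\in G$ with $\nu\leq CL^{\gamma(W)}$ and
$$
\min_{1\leq i\leq\nu}|\Ad(g_i)\xi|<1/L,\qquad \xi\in W,\ |\xi|\leq3 .
$$
\end{lemma}
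\begin{proof}
There are finitely many nilpotent orbits, so we may assume that $W=\Ad(G)e$ with $e\neq0$. After conjugation, $h$ is a dominant element of $\mathfrak a$. Then $\gamma(e)=\rho(h)$, the spaces $\g_j$ are mutually orthogonal, and $AN$ preserves $\g_{\geq2}=\bigoplus_{j\geq2}\g_j$. Consequently $W\subseteq\Ad(K)\g_{\geq2}$. For all $t\geq0$ and $\xi\in W$ there is thus $x\in K\exp(th)$ with
$$
|\Ad(x^{-1})\xi|\leq e^{-2t}|\xi| .
$$

Fix a compact symmetric neighbourhood $\Omega$ of the identity. The Cartan projection of $K\exp(th)\Omega$ stays within a bounded distance of $th$, and the density of Haar measure in Cartan coordinates is $O(e^{2\rho(H)})$. This set therefore has measure $O(e^{2t\rho(h)})$. Choose a maximal family $x_1,\ldots,x_\nu\in K\exp(th)$ for which the sets $x_i\Omega$ are disjoint. Then $\nu\leq Ce^{2t\gamma(e)}$.

By maximality, each $x\in K\exp(th)$ satisfies $x_i^{-1}\in\Omega^2x^{-1}$ for some $i$. Hence $\min_i|\Ad(x_i^{-1})\xi|\leq C_1e^{-2t}|\xi|$ on $W$, with $C_1\geq1$ independent of $t$. It remains to take $e^{2t}=4C_1L$ and $g_i=x_i^{-1}$.
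\end{proof}

Combined with Proposition \ref{approx}, this lemma allows us to recover a vector from the lower $K$-types of finitely many of its translates.

\begin{proposition}\label{recover}
Let $E$ and $W$ be as in Proposition \ref{approx}, and let $L$ and $g_1,\ldots,g_\nu$ be as in Lemma \ref{cover}. There are real functions $\chi_1,\ldots,\chi_\nu\in\D(\g)$, depending only on $W$, $L$ and the $g_i$, such that $\sum_i\chi_i^2\leq1$ and
$$
\Big\|v-\sum_{i=1}^\nu\Op_{1/R}(\chi_i)\,\pi(g_i)^{-1}S_{R/L}\,\pi(g_i)v\Big\|\leq o(1)\|v\|,\qquad v\in V_R,
$$
as $R\to\infty$. For $W=\Nil$ the error term is uniform in the sense of Proposition \ref{approx}.
\end{proposition}
\begin{proof}
Set $\eta_i(\xi)=\eta(L|(\Ad(g_i)\xi)_\kk|)$ and $b=\sum_i\eta_i^2$. By Lemma \ref{cover}, $b\geq1$ on an open neighbourhood $O$ of the compact set $Z$. Choose $\chi\in\D(O)$ with $0\leq\chi\leq1$ and $\chi=1$ near $Z$, and set $\chi_i=\chi\eta_i/b$. Then $\sum_i\chi_i^2=\chi^2/b\leq1$ and $\sum_i\chi_i\eta_i=\chi$. Parts $(ii)$ and $(iii)$ of Lemma \ref{calculus} give
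$$
\pi(g_i)^{-1}S_{R/L}\,\pi(g_i)=\Op_{1/R}(\eta_i)+o(1).
$$
By part $(i)$, the sum of operators in the statement equals $\Op_{1/R}(\chi)+o(1)$. Now apply Proposition \ref{approx}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use Proposition \ref{recover} with $W=\Nil$ and $L=4$, so that the $g_i$ and $\chi_i$ depend only on $G$. Let $Q$ be the union of $K$, $\exp(\supp\kappa)$ and the points $g_i^{\pm1}$. Set $M=\sup_Qw\geq1$. Below, $C_1,C_2\geq1$ depend only on $G$.

Choose $C_0=C_0(G,w,m)$ such that the factor $o(1)$ in Proposition \ref{recover}, for the globalization $E'$, is at most $1/2$ when $R\geq C_0\Lambda$. Absorbing the error and using \eqref{bounded}, we find that
$$
\|u\|_{E'}\leq C_1M^2\max_i\|S_{R/4}\,\pi'(g_i)u\|_{E'},\qquad u\in V'_R,\ R\geq C_0\Lambda .
$$
Set $c(R)=\|T|_{V_R}\|_{E\to E'}$ and let $v\in V_R$. We apply the last inequality to $u=Tv$. By \eqref{intertwine}, and because $S_{R/4}$ takes values in $V_{R/2}$,
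$$
\|Tv\|_{E'}\leq C_1M^2\max_i\|TS_{R/4}\,\pi(g_i)v\|_{E'}\leq C_2M^4c(R/2)\|v\|_E .
$$
With $s_0=\log_2C_2$, this says that $c(R)\leq2^sc(R/2)$ for all $R\geq C_0\Lambda$. Let $n\geq0$ be the least integer with $2^{-n}R\leq C_0\Lambda$. Since $c$ is non-decreasing, $c(R)\leq2^{ns}c(C_0\Lambda)$. The theorem follows from $2^n\leq2R/(C_0\Lambda)$.
\end{proof}

\section{The Sobolev gap of unitary representations}\label{sect-unitary}
We now take $w=1$ and determine the exponent. From here on, $V\neq0$ is a unitary Harish-Chandra module with Hilbert completion $(\pi,\mathcal H)$ and Hilbert norm $\|\cdot\|$. It is called tempered if $\pi$ is weakly contained in $L^2(G)$.

\begin{theorem}\label{sharp}
Let $V$ be a unitary Harish-Chandra module. Then $s(V,1)\leq\gamma(\WF(V))$. Equality holds if $V$ is irreducible and tempered.
\end{theorem}

The dual of a $G$-continuous norm is a $G$-continuous norm on the contragredient module \cite{B-K}. Thus, if $p\in\Norm(V,1)$, then
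$$
p^*(u)=\sup\{|\langle v,u\rangle|\mid v\in V,\ p(v)\leq1\}
$$
also defines an element of $\Norm(V,1)$. This will be used for both inequalities.

\begin{proof}[Proof of the upper bound]
Set $\gamma=\gamma(\WF(V))$. Fix $L>2$, apply Proposition \ref{recover} with $W=\WF(V)$ and write $r=1/R$. The function $b=(2-\sum_i\chi_i^2)^{1/2}$ is real and differs from a constant by an element of $\D(\g)$. By Lemma \ref{calculus}$(i)$,
$$
\sum_i\Op_r(\chi_i)^2+\Op_r(b)^2=2+o(1).
$$
All these operators are self-adjoint, whence $\sum_i\|\Op_r(\chi_i)v\|^2\leq(2+o(1))\|v\|^2$. Pairing the approximation of Proposition \ref{recover} with $v$ and using the Cauchy--Schwarz inequality, we obtain, for all large $R$,
\begin{equation}\label{square}
\|v\|^2\leq3\sum_{i=1}^\nu\|S_{R/L}\,\pi(g_i)v\|^2,\qquad v\in V_R .
\end{equation}

Let $p\in\Norm(V,1)$. We may assume that $G$ acts isometrically on its completion. Let $c(R)$ be the least constant such that $\|v\|\leq c(R)p(v)$ on $V_R$. By \eqref{intertwine}, the vector $S_{R/L}\pi(g_i)v\in V_{2R/L}$ may be computed in the completion for $p$, so its $p$-norm is at most $Cp(v)$. Since $\nu\leq CL^\gamma$, \eqref{square} implies
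$$
c(R)\leq C_1L^{\gamma/2}c(2R/L)
$$
for all large $R$, where $C_1\geq1$ does not depend on $L$. Iteration gives $c(R)=O(R^t)$ with $t=\log(C_1L^{\gamma/2})/\log(L/2)$. As $L$ is arbitrary, for every $\varepsilon>0$ we have
\begin{equation}\label{half}
\|v\|\leq CR^{\gamma/2+\varepsilon}p(v),\qquad v\in V_R,\ R\geq1 .
\end{equation}

Given $v\in V_R$, choose a linear form $\ell$ on $V$ with $|\ell|\leq p$ and $\ell(v)=p(v)$. Then $\ell\circ S_R=\langle\cdot,u\rangle$ for some $u\in V_{2R}$ with $p^*(u)\leq C$. Applying \eqref{half} to $p^*$ and $u$, we get
$$
p(v)=\langle v,u\rangle\leq CR^{\gamma/2+\varepsilon}\|v\| .
$$
Together with \eqref{half} for a second norm $q\in\Norm(V,1)$, this yields $p\leq CR^{\gamma+2\varepsilon}q$ on $V_R$. Lemma \ref{gap-types} finishes the proof.
\end{proof}

For the lower bound we construct vectors all of whose matrix coefficients against a fixed vector are small. The next lemma deals with the elements $g$ for which $J(g)$ is small, and the one after it with the others.

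\begin{lemma}\label{near}
Let $e\in\Nil\setminus\{0\}$. There is an open neighbourhood $O$ of $e$ such that, for all $a\in\D(O)$, $v_0\in V$, $0<\varepsilon<1/2$ and $n\in\N$,
$$
\sup\{\|\Op_{1/R}(a)\pi(g)v_0\|\mid J(g)\leq R^{(1-2\varepsilon)\gamma(e)}\}=O(R^{-n}),\qquad R\to\infty .
$$
\end{lemma}
\begin{proof}
Let $\sigma$ be the representation of $G$ on $\bigwedge\g$. The largest eigenvalue of ${\rm d}\sigma(h)$ is the positive integer $d=2\gamma(e)$, so ${\rm d}\sigma(e)^d\neq0$. Hence there is $c>0$ such that, for $|e'-e|\leq c$ and $g\in G$,
\begin{equation}\label{exterior}
c\leq\|{\rm d}\sigma(e')^d\|=\|\sigma(g)\,{\rm d}\sigma(\Ad(g^{-1})e')^d\,\sigma(g)^{-1}\|\leq CJ(g)^2|\Ad(g^{-1})e'|^{2\gamma(e)} .
\end{equation}
Let $O$ be the ball of radius $c/2$ about $e$.

Let $R$ be large and $J(g)\leq R^{(1-2\varepsilon)\gamma(e)}$. We claim that there is $Y\in\g$ with
$$
|Y|\leq1,\qquad|\Ad(g^{-1})Y|\leq R^{1-\varepsilon},\qquad|B(Y,e)|\geq c .
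$$
If not, then $|B(Y,e)|\leq c|Y|+cR^{\varepsilon-1}|\Ad(g^{-1})Y|$ for all $Y\in\g$. The Hahn--Banach theorem then provides $e'$ with $|e-e'|\leq c$ and $|\Ad(g^{-1})e'|\leq cR^{\varepsilon-1}$. For this $e'$ the right-hand side of \eqref{exterior} is $O(R^{-2\varepsilon\gamma(e)})$, which is impossible for large $R$. This proves the claim.

Lemma \ref{derivatives}$(ii)$ applies to $\mathcal Y=\{Y\mid|Y|\leq1,\ |B(Y,e)|\geq c\}$. For $Y$ as in the claim,
$$
\|{\rm d}\pi(Y)^j\pi(g)v_0\|=\|{\rm d}\pi(\Ad(g^{-1})Y)^jv_0\|\leq C_jR^{(1-\varepsilon)j}.
$$
Thus $\|\Op_{1/R}(a)\pi(g)v_0\|\leq C_nR^{-\varepsilon n}$ for every $n$, with $C_n$ independent of $g$.
\end{proof}

Let $\Xi$ be the basic spherical function of Harish-Chandra and let $A_G$ be the split component of the center of $G$. Then $\Xi^2\leq C_\varepsilon J^{\varepsilon-1}$ for all $\varepsilon>0$, and $\Xi^3$ is integrable on $G/A_G$ \cite[Section 4.5]{Wallach}. If $V$ is tempered, the theorem of Cowling, Haagerup and Howe \cite{C-H-H} states that
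\begin{equation}\label{CHH}
|\langle u,\pi(g)v\rangle|\leq(d_ud_v)^{1/2}\,\Xi(g)\|u\|\|v\|,\qquad u,v\in V,
\end{equation}
where $d_u$ is the dimension of the span of $\pi(K)u$.

\begin{lemma}\label{far}
Let $V$ be tempered and let $v_0\in V$. There is $C>0$ such that
$$
\int_K|\langle\pi(k)u,\pi(g)v_0\rangle|^2\dd k\leq C\,\Xi(g)^2\|u\|^2,\qquad u\in\mathcal H,\ g\in G .
$$
\end{lemma}
\begin{proof}
Set $y=\pi(g)v_0$. The integral is the quadratic form of the positive compact operator $\int_K\langle\cdot,\pi(k)y\rangle\pi(k)y\dd k$, which commutes with $K$. The eigenspace of its largest eigenvalue $\mu$ contains a $K$-irreducible subspace, say of dimension $d$ and with orthogonal projection $P$. Taking the trace on this subspace gives $\mu d=\|Py\|^2$. By \eqref{CHH}, $\|Py\|^2\leq Cd\,\Xi(g)^2$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{sharp}]
Let $V$ be irreducible and tempered. Let $e\in\WF(V)\setminus\{0\}$ and $s>s(V,1)$. We have to show that $s\geq\gamma(e)$.

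Fix $v_0\in V\setminus\{0\}$, $0<\varepsilon<1/3$ and $\beta>3$. The group $A_G$ acts by a unitary character, so we may define
$$
p(v)=\Big(\int_{G/A_G}|\langle v,\pi(g)v_0\rangle|^\beta\dd g\Big)^{1/\beta}.
$$
Summing \eqref{CHH} over the $K$-types shows that $p$ is continuous on $\mathcal H^\infty$. It is $G$-invariant, and it is a norm by irreducibility. Hence $p\in\Norm(V,1)$. Lemma \ref{gap-types}, applied to $p^*$ and $p$, gives
\begin{equation}\label{assumed}
\|v\|^2\leq p^*(v)p(v)\leq CR^sp(v)^2,\qquad v\in V_R,\ R\geq1 .
\end{equation}

Take $O$ as in Lemma \ref{near}. Since $e\in\WF(V)$, there are $a\in\D(O)$, $n_0\in\N$, a sequence of values $R\to\infty$ and unit vectors $u_R\in\mathcal H$ such that
$$
\|\Op_{1/R}(a)u_R\|\geq R^{-n_0}.
$$
The adjoint of Lemma \ref{derivatives}$(i)$ shows that $\|\Delta_K^n\Op_{1/R}(a)\|=O(R^{2n})$ for all $n$. The distance from $\Op_{1/R}(a)u_R$ to $V_{R^{1+\varepsilon}}$ is therefore $O(R^{-2\varepsilon n})$ for all $n$. For large $R$ in our sequence, let $u$ be the orthogonal projection of $\Op_{1/R}(a)u_R$ onto $V_{R^{1+\varepsilon}}$, normalized to have norm $1$. Set
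$$
\Phi(g)=\int_K|\langle\pi(k)u,\pi(g)v_0\rangle|^2\dd k .
$$
We apply Lemma \ref{near} to $\overline a$ and use that $J(k^{-1}g)=J(g)$. This shows that $\Phi(g)=O(R^{-n})$ for all $n$, uniformly for $J(g)\leq R^{(1-2\varepsilon)\gamma(e)}$. By Lemma \ref{far}, $\Phi\leq C\Xi^2\leq C'J^{\varepsilon-1}$ on $G$. Altogether,
\begin{equation}\label{Phi}
\Phi(g)\leq C\min\{\Xi(g)^2,R^{-(1-3\varepsilon)\gamma(e)}\},\qquad g\in G .
\end{equation}

The positive operator $\int_K\langle\cdot,\pi(k)u\rangle\pi(k)u\dd k$ has trace $1$ and range in $V_{R^{1+\varepsilon}}$. Let $(y_j)$ be an orthonormal basis of this space consisting of eigenvectors, with eigenvalues $\mu_j$. Then $\Phi(g)=\sum_j\mu_j|\langle y_j,\pi(g)v_0\rangle|^2$. Consider the unit vectors $v=\sum_j\pm\mu_j^{1/2}y_j$ with independent random signs. By Khintchine's inequality and \eqref{Phi},
$$
\mathbb E\,p(v)^\beta\leq C\int_{G/A_G}\Phi^{\beta/2}\dd g\leq C'R^{-(1-3\varepsilon)(\beta-3)\gamma(e)/2}\int_{G/A_G}\Xi^3\dd g .
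$$
For a suitable choice of signs, \eqref{assumed} with $R^{1+\varepsilon}$ in place of $R$ now yields
$$
1\leq CR^{(1+\varepsilon)s-(1-3\varepsilon)(1-3/\beta)\gamma(e)} .
$$
As $R$ is arbitrarily large, the exponent is non-negative. Letting $\varepsilon\to0^+$ and $\beta\to\infty$, we conclude that $s\geq\gamma(e)$.
\end{proof}

\begin{corollary}\label{largest}
The maximum of $s(V,1)$ over the unitary dual of $G$ is $\gamma(\Nil)$.
\end{corollary}
\begin{proof}
Every nilpotent orbit meets the Lie algebra $\mathfrak n$ of $N$. By Theorem \ref{sharp}, it thus suffices to show that each $e\in\mathfrak n$ lies in the wave front set of an irreducible tempered module.

Let $P\supset AN$ be the minimal parabolic subgroup and consider the representation $\pi$ on square integrable half-densities on $G/P$. The form $B(\cdot,e)$ vanishes on the Lie algebra of $P$, so it defines a covector $\zeta$ at the base point. In local coordinates $y$ centered at that point, let $u_r$ be the unit vector proportional to $\eta(|y|/\sqrt r)e^{-i\zeta\cdot y/r}$. Then $\langle\pi(\exp rx)u_r,u_r\rangle\to e^{iB(x,e)}$ for all $x\in\g$ as $r\to0^+$. By dominated convergence, $\langle\Op_r(a)u_r,u_r\rangle\to a(e)$ for all $a\in\D(\g)$. Since $\pi$ is a finite sum of irreducible tempered representations, $e$ lies in the wave front set of one of them.
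\end{proof}

\begin{example}
Let $G=\SL(n,\R)$. The simple roots take values in $\{0,1,2\}$ on the dominant element $h$ of any $\mathfrak{sl}_2$-triple. Hence $\gamma$ is largest on the regular nilpotent elements, for which $h=\operatorname{diag}(n-1,n-3,\ldots,1-n)$. The largest gap in the unitary dual is therefore
$$
\sum_{1\leq i<j\leq n}(j-i)=\frac{n(n^2-1)}6 .
$$
For $n=2$ this is the value $1$ found in \cite{BGKKS}.
\end{example}

Temperedness entered the proof of the lower bound only through \eqref{CHH}. We have not been able to dispense with it, and we leave the following question open.

\begin{problem}
\emph{Is $s(V,1)=\gamma(\WF(V))$ for every irreducible unitary Harish-Chandra module $V$?}
\end{problem}

\end{document}
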